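\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\usepackage[sans]{dsfont}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\CB{{\mathcal B}}
\def\CC{{\mathcal C}}
\def\CD{{\mathcal D}}
\def\CE{{\mathcal E}}
\def\CG{{\mathcal G}}
\def\CN{{\mathcal N}}
\def\CO{{\mathcal O}}
\def\CQ{{\mathcal Q}}
\def\one{\mathds{1}}
\def\<{\langle}
\def\>{\rangle}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\op}{\operatorname{Op}}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\SSb}{\operatorname{SS}_b}

\title[A trapping obstacle with a polynomial resonance-free region]
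{A trapping obstacle with a resonance-free region of polynomial size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $n\geq5$, we construct a trapping obstacle with real algebraic boundary whose Dirichlet Laplacian has no large resonances in the region $\im\lambda\geq-(\re\lambda)^{\delta}$, for any $\delta<1/15$. Yet, on every line $\im\lambda=-a<0$, the cut-off resolvent exceeds $\exp(ca|\lambda|^{1/9})$ along a sequence, even when it is truncated on a ring far from the obstacle. In odd dimension, this obstacle has a spectral gap and a wave trace which is smooth for $t\neq0$, although it carries closed rays and the local energy of smooth waves does not decay exponentially.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

We study how far the resonances of an obstacle control its cut-off resolvent and the decay of waves. We construct a trapping obstacle whose resonances move away from the real axis like a power of the frequency, and whose cut-off resolvent is nevertheless not polynomially bounded on any horizontal line below the axis.

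Let $K\subset\R^n$ be a compact obstacle with smooth boundary and connected exterior $\Omega$, and let $R(\lambda)=(-\Delta_D-\lambda^2)^{-1}$ be the resolvent of the Dirichlet Laplacian in $\Omega$. For $\chi\in C_0^\infty(\R^n;[0,1])$ equal to $1$ near $K$, the operator $R_\chi(\lambda)=\chi R(\lambda)\chi$ continues meromorphically from $\im\lambda>0$ across the positive real axis, and to $\C$ if $n$ is odd. Its poles are the resonances (see \cite{DZ}). The obstacle is trapping if some generalized ray, in the sense of Melrose and Sj\"ostrand \cite{MS}, is bounded.

A non-trapping obstacle has finitely many resonances in any logarithmic neighborhood of the real axis. If its boundary is analytic, Popov \cite{Po} and Bardos, Lebeau and Rauch \cite{BLR} obtained a resonance-free region of size $|\lambda|^{1/3}$. In the trapping situations treated in the literature, the resonances are much closer to the axis. They converge to it for stable trapping \cite{TZ}. Infinitely many of them lie in a strip for two strictly convex bodies \cite{Ik83}, and for several analytic ones under the no-eclipse condition \cite{CP}. Ikawa conjectured that such a strip exists for every trapping obstacle (see \cite{CP}). Moreover, a singularity of the wave trace at a non-zero time forces infinitely many resonances into a logarithmic neighborhood of the axis \cite{SZ93}.

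A second question is the size of the resolvent where there are no resonances. Bony and Petkov \cite{BP06} proved that a resonance-free strip implies a polynomial bound for $R_\chi$ on the real axis. In \cite{BP13}, they showed that, below the axis, $R_\chi$ is controlled by the resolvent truncated on a distant ring $\CC_{b,b'}=\{b<|X|<b'\}$, which is the operator appearing in the scattering amplitude. These results leave open whether the polynomial bound persists inside the strip, which is what exponential decay of the local energy requires. Such bounds are known under hyperbolicity assumptions (see e.g. \cite{Ik88,Va}). They are also a hypothesis in the work of Petkov and Stoyanov \cite{PS}, who exclude certain trapped rays when a logarithmic region is free of resonances. Bony, Fujii\'e, Ramond and Zerzeri \cite{BFRZ} showed that cancellations can enlarge a resonance-free strip by a fixed amount, with a resolvent that remains polynomially bounded.

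We now define the obstacle. Let $n\geq5$. We write $X=(X',X_4)\in\R^n$, with $X'=(X_1,X_2,X_3)\in\C\times\C\times\R^{n-5}$ and $X_4\in\R$, and we set
\begin{align*}
N&=|X_1|^2+4|X_2|^2,\qquad\qquad \mathsf q=|X_1^2-\sqrt2X_2|^4+(N-1)^2+|X_3|^4,\\
\mathsf f&=N-1+\big(1+\Lambda(\tfrac12-|X_1|^2)\big)\big((\im X_1^2\overline{X_2})^2+|X_3|^2\big)-(N+|X_3|^2-1)^6 .
\end{align*}
The obstacle is
\begin{equation}\label{K}
K=\{\Phi\geq0\},\qquad \Phi=\mathsf f-(X_4^2-1)\,\mathsf q-\Lambda'(X_4^2-1)^5 ,
\end{equation}
where $\Lambda$ is a large constant and $\Lambda'$ is large with respect to $\Lambda$. Our main result is the following.

\begin{theorem}\sl\label{t1}
The obstacle \eqref{K} is homeomorphic to a ball, has an analytic boundary and is trapping. For every $0<\delta<1/15$, there exists $C>0$ such that it has no resonance in
\[
\{\lambda\in\C;\ \re\lambda\geq C,\ \im\lambda\geq-(\re\lambda)^\delta\}.
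\]
\end{theorem}

The trapping is nevertheless strongly felt by the resolvent.

\begin{theorem}\sl\label{t2}
Let $\chi$ be as above. There exists $c>0$ such that, for all $a>0$,
\[
\limsup_{k\to+\infty}\ k^{-1/9}\ln\|R_\chi(k-ia)\|\geq ca .
\]
The same holds for $\one_{\CC_{b,b'}}R(\lambda)\one_{\CC_{b,b'}}$ when $1\ll b<b'$.
\end{theorem}

By contrast, the resolvent truncated on such a ring is $\CO(1/\lambda)$ on the real axis \cite{Bu02}. In odd dimension, the two theorems have the following consequences.

\begin{corollary}\sl\label{c1}
Let $n\geq5$ be odd and let $K$ be given by \eqref{K}.

$i)$ Some half-plane $\im\lambda\geq-a$, $a>0$, contains no resonance, and every such half-plane contains only finitely many.

$ii)$ The wave trace is $C^\infty$ on $\R\setminus\{0\}$, although $K$ has closed rays of length $2\pi$.

$iii)$ Let $\varepsilon(t)>0$ be $\CO(t^{-\infty})$ as $t\to+\infty$. There exists a solution in $C^\infty(\R\times\overline\Omega)$ of the Dirichlet wave equation, with compactly supported Cauchy data, whose local energy near $K$ is not $\CO(\varepsilon(t))$.
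\end{corollary}

\begin{remark}\sl
$i)$ Thus no resonance-free strip, nor even a region of polynomial size, implies exponential decay of the local energy outside an obstacle, whatever the loss of derivatives. Expansions of waves in resonances with an exponentially small remainder fail for $K$, and so does Ikawa's conjecture.

$ii)$ The construction needs five dimensions, and we obtain nothing for $n\leq4$. We do not claim that the exponents $1/15$ and $1/9$ are optimal.
\end{remark}

The mechanism can be described as follows. The only bounded rays glide along two closed geodesics of $\partial K$. Near one of them, after separation of an angle and with $h\approx1/\lambda$, the operator $-h^2\Delta-1$ resembles
\[
(hD_x)^2-x_2(x_1^4+x_2^4)+(1-x_1)\big((hD_y)^2+y\big),\qquad x\in\R^2,\ y>0,
\]
up to harmonic oscillators in the other variables. A gliding particle has no transversal energy and can rest at $x=0$. A wave has transversal energy at least $h^{2/3}$, and is therefore pushed away by a force of that size. As for the Stark operator, this leaves no resonance near the real axis, although the wave needs a time $h^{-\kappa}$, $\kappa>0$, to leave. During that time, a resonant state is amplified exponentially. The point is to keep this amplification below $e^{ch^{-1/3}}$, which is the inverse of the size of the creeping waves returning from the rest of the obstacle.

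The use of Lebeau's theorem on Gevrey $3$ singularities \cite{Le} to exclude resonances comes from \cite{Po,BLR}. The energy $h^{2/3}$ is also responsible for the resonance-free region of strictly convex obstacles \cite{HL,SZ95}. Exponential weights built on escape functions go back to Helffer and Sj\"ostrand \cite{HS}. For hyperbolic equations with non-self-adjoint generators, Renardy \cite{Re} showed that the spectrum need not determine the growth rate.

The paper is organized as follows. Section \ref{s2} describes the rays and gives an escape function near the closed ones. In Section \ref{s3}, we localize the resonant states. Theorem \ref{t1} is proved in Section \ref{s4}, Theorem \ref{t2} in Section \ref{s5} and Corollary \ref{c1} in Section \ref{s6}. Appendix \ref{sA} collects the properties of the FBI transform that we use.

\section{The obstacle and its rays}\label{s2}

The polynomial $\mathsf q$ vanishes exactly on the curve $\gamma(\theta)=(2^{-1/2}e^{i\theta},8^{-1/2}e^{2i\theta},0)$. We set $\gamma_\pm=\gamma\times\{\pm1\}$. The part of highest degree of $\mathsf f+\mathsf q$ is $-(N+|X_3|^2)^6$. Hence $X'\cdot\nabla(\mathsf f+\mathsf q)<0$ outside some ball, and we take $\Lambda'$ larger than the maximum of $|\mathsf f+\mathsf q|$ on this ball. The section $K\cap\{X_4=0\}=\{\mathsf f+\mathsf q+\Lambda'\geq0\}$ is then compact and strictly star-shaped. Moreover,
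\[
-X_4\partial_{X_4}\Phi=2X_4^2\big(\mathsf q+5\Lambda'(X_4^2-1)^4\big),
\]
and on $\gamma_\pm$ we have $\Phi=0$ and $\nabla\Phi=\nabla N\neq0$. So $\partial K$ is non-singular, and $K$ is a union of vertical segments centered on that section. In particular, $K$ is homeomorphic to a ball and $\Omega$ is connected. The unit normal $\nu$ pointing into $\Omega$ satisfies
\begin{equation}\label{nu}
X_4\nu_4>0\ \text{ unless }X_4=0\text{ or }X\in\gamma_\pm,\qquad\qquad X\cdot\nu>0\ \text{ if }X_4=0 .
\end{equation}

The obstacle is invariant under the circle action $(X_1,X_2)\mapsto(e^{i\theta}X_1,e^{2i\theta}X_2)$, under complex conjugation of $(X_1,X_2)$, and under the changes of sign of $X_3$ and of $X_4$. The angular momentum $\sigma=\Xi\cdot(iX_1,2iX_2,0,0)$, where $\Xi$ is dual to $X$, is conserved along the rays.

Rays are parametrized by length. Since $\partial K$ is compact and algebraic, lines have contact of finite order with it. Hence a ray is determined by any of its points, and the generalized flow is continuous on the compressed sphere bundle (see \cite{MS} and \cite[Section 24.3]{Ho}). As $|\gamma'|=1$ and $\gamma''=-\nabla N/2$ is a positive multiple of $\nu$, the curves $\gamma_\pm$, with either orientation, are gliding rays with $|\sigma|=1$. We call them the closed rays. In particular, $K$ is trapping.

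\begin{lemma}\sl\label{l1}
$i)$ A ray whose past is bounded and contained in a hyperplane $X_4=\text{const}$ is a closed ray.

$ii)$ Along a ray with bounded past, $|X_4|$ is non-decreasing, and the ray converges to a closed ray as $t\to-\infty$.
\end{lemma}

\begin{proof}
A ray satisfies $\ddot X=\nu\mu$, where $\mu\geq0$ is a measure carried by the times when $X\in\partial K$. Thus
\[
\tfrac12(X_4^2)''=\dot X_4^2+X_4\nu_4\,\mu\geq0,\qquad\qquad\tfrac12(|X|^2)''=1+X\cdot\nu\,\mu .
\]
Consider a ray as in $i)$. If $X_4=0$, then $(|X|^2)''\geq2$ on the past by \eqref{nu}, which is impossible. Otherwise, \eqref{nu} shows that $\mu$ is carried, in the past, by the times when $X\in\gamma_\pm$. Suppose that the ray is not closed. By uniqueness it is never tangent to $\gamma_\pm$, so these times are isolated. The past is then a polygon with infinitely many vertices, all on $\gamma_\pm$. After a rotation, one of them lies above $\gamma(0)$. There, the vector $\ell_0=(-4\sqrt2,\sqrt8,0,0)$ is tangent to $\partial K$, and
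\[
\ell_0\cdot(\gamma(\theta)-\gamma(0))=2(1-\cos\theta)^2 .
\]
So the incoming velocity has a negative component along $\ell_0$ and the outgoing one a positive component. This contradicts the law of reflection and proves $i)$.

Since $X_4^2$ is convex, it is non-decreasing along a ray with bounded past, and constant along a bounded ray. Hence the closed rays are the only bounded rays. The $\alpha$-limit set of a ray with bounded past is connected and consists of bounded rays, and $ii)$ follows.
\end{proof}

Let $\Gamma$ be the set of points of the compressed sphere bundle whose past is bounded. It is closed, and $|\sigma|=1$ on $\Gamma$. We next give a normal form near $\gamma_+$. Set $d=n-2$.

\begin{lemma}\sl\label{l2}
Near $\gamma_+$, there are analytic coordinates $(\theta,x',y)$, $x'\in\R^d$, in which $\Omega=\{y>0\}$, $\gamma_+=\{x'=0,y=0\}$ and the circle acts by translation in $\theta$. Let $p(x',\xi',y,\eta)$ be the restriction of $|\Xi|^2$ to $\sigma=1$. There are linear symplectic coordinates $\rho=(x,\xi,o)\in\R^2\times\R^2\times\R^{2d-4}$ on $T^*\R^d$, with $\xi$ dual to $x$ and $x_2=X_4-1$, such that
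\begin{equation}\label{nf}
p=1-x_2W(x)+x_2\,\ell(x)\cdot(\xi,o)+\CB(\rho,y)[\xi,o,\eta]+y\,b(\rho,y).
\end{equation}
Here $\CB$ is a quadratic form, all the coefficients are analytic, and
\begin{itemize}
\item[$(a)$] $W=c_1x_1^4+c_2x_2^4+\CO(|x|^5)$ with $c_1,c_2>0$, and $\ell=\CO(|x|^3)$;
\item[$(b)$] $b(0)=1$ and $\CB(0)=\CB_1(\xi)+\CB_2(o)+10\eta^2$, with $\CB_1,\CB_2$ positive definite;
\item[$(c)$] $\partial_{x_2}b(0)=0$, $\partial_{x_2}\CB(0)=0$, $\partial_{x_1}b(0)<0$, and $\partial_{x_1}\CB(0)$ is negative definite on $\{\xi=0\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $X_1=r_1e^{i\theta_0}$, $X_2=r_2e^{i(2\theta_0+\psi_1)}$, $\psi'=X_3$, $\psi=(\psi_1,\psi')$, $z=X_4-1$ and $Y=1/N-1$. Stars denote dual variables. For $\sigma=1$, the angular part of $|\Xi|^2$ is
\[
\frac{(1-2\psi_1^*)^2}{r_1^2}+\frac{(\psi_1^{*})^2}{r_2^2}=1+Y+\frac N{r_1^2r_2^2}\Big(\psi_1^*-\frac{2r_2^2}N\Big)^2 .
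\]
Let $\alpha(r_1,r_2)$ be constant along the gradient lines of $N$ and equal to $\frac14-2r_2^2$ on $N=1$. On $N=1$, we have $r_1^2=\frac12+2\alpha$ and $r_2^2=\frac18-\frac\alpha2$. Put $\theta=\theta_0+(\frac14-\alpha)\psi_1$. In the coordinates $(\theta,\alpha,z,\psi,Y)$,
\begin{equation}\label{p0}
p=1+Y+g_1(Y^{*})^2+g_2(\alpha^*-\psi_1)^2+g_3(\psi_1^*+Yg_4)^2+|\psi'^*|^2+(z^{*})^2 .
\end{equation}
The $g_j$ are functions of $(\alpha,Y)$ independent of $\Lambda,\Lambda'$, with $g_2>0$. On $Y=0$, we have $g_1=10-24\alpha$ and $g_3=(\frac1{16}-\alpha^2)^{-1}$.

Since $\Phi$ is even in $\psi$, solving $\Phi=0$ gives $\Omega=\{Y>V(\alpha,z)+Q(\alpha,z,\psi)[\psi]\}$, where $Q$ is a quadratic form and
\begin{gather*}
V=-z\big(162\alpha^4+32\Lambda'z^4+\CO(|\alpha,z|^5)\big),\qquad Q(\alpha,z,0)=Q_0(\alpha)+\CO(|\alpha,z|^3),\\
Q_0(\alpha)[\psi]=(1-2\Lambda\alpha)\big((\tfrac12+2\alpha)^2(\tfrac18-\tfrac\alpha2)\psi_1^2+|\psi'|^2\big).
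\end{gather*}
We replace $Y$ by $y=e^\alpha(Y-V-Q[\psi])$ and $\psi$ by $e^{-\alpha}\psi$, and we set $x'=(\alpha,z,\psi)$. In terms of the new variables, the old $Y^*,\psi^*,\alpha^*,z^*$ are respectively
\[
e^\alpha\eta,\qquad e^{-\alpha}\psi^*+\CO(\psi)\eta,\qquad\alpha^*-\psi\cdot\psi^*+(y+\CO(J))\eta,\qquad z^*+\CO(J)\eta,
\]
with $J=|\alpha,z|^4+|\psi|^2$. Substituting in \eqref{p0}, we find $p=1+V+H+H'$, where
\begin{align*}
H={}&e^{-\alpha}y+e^{2\alpha}(10-24\alpha)\eta^2+e^{2\alpha}Q_0(\alpha)[\psi]+g_2(\alpha^*-e^\alpha\psi_1)^2\\
&+e^{-2\alpha}\big(g_3(\psi_1^{*})^2+|\psi'^*|^2\big)+(z^{*})^2
\end{align*}
and the $g_j$ are taken at $Y=0$. The remainder $H'$ has two kinds of terms. The first are $\CO(V)\psi_1^*+\CO(V^2)$, with coefficients depending on $(\alpha,z)$ only. The others are multiples of $y$ or of a product of two of $\alpha^*,z^*,\psi,\psi^*,\eta$, with coefficients which vanish at the origin together with their derivatives in $(\alpha,z)$.

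On $\alpha^*=z^*=0$, the derivative $\partial_\alpha H|_{\alpha=0}$ is the sum of $-y-4\eta^2-32(\psi_1^{*})^2-2|\psi'^*|^2$, of $-2\Lambda Q_0(0)[\psi]$, and of a quadratic form in $\psi$ independent of $\Lambda$. We fix $\Lambda$ so large that the total form in $\psi$ is negative definite.

Finally, let $b_0=g_2(0)/(g_2(0)+\frac1{32})$ and make the symplectic change
\[
x=(\alpha-b_0\psi_1^*,z),\qquad\xi=(\alpha^*,z^*),\qquad o=(\psi_1-b_0\alpha^*,\psi',\psi^*).
\]
It removes the cross term between $\alpha^*$ and $\psi_1$ in $H|_{\alpha=0}$, which gives $(b)$. Expanding $V(x_1+b_0\psi_1^*,x_2)$ in $\psi_1^*$, we obtain \eqref{nf}, $(a)$ and $(c)$.
\end{proof}

Fix $e=(e_1,1)$, with $e_1>0$ so small that $\partial_e(x_2W)\geq c|x|^4$ near $0$. For $r\geq0$, we set
\[
G_r=(x+re)\cdot\xi,\qquad\CD a=\{a,G_r\}=\xi\cdot\partial_\xi a-(x+re)\cdot\partial_xa,\qquad S=|\xi|^2+|o|^2+\eta^2+y .
\]

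\begin{lemma}\sl\label{l3}
There exist $\rho_1,c,C_0>0$ and, for small $r>0$, smooth functions $\beta_r(\rho,y)\in[0,6]$ with $\nabla\beta_r=\CO(1/r)$, such that
\begin{equation}\label{esc}
\{p,G_r\}+\beta_r\,(p-1-\CE)\geq c\big(|\xi|^2+rS+r|x|^4\big)
\end{equation}
for $|\rho|\leq\rho_1$, $0\leq y\leq\rho_1$, $\eta\in\R$ and $C_0\CE\leq r^5$. In the same set, $\{p,G_0\}\geq c(S+|x_2||x|^4)$ when $p=1$.
\end{lemma}

\begin{proof}
Put $\varrho=|(\rho,y)|$. By $(a)$,
\[
\CD(-x_2W)\geq5x_2W+cr|x|^4-C|x_2||x|^5,\qquad\CD\big(x_2\ell\cdot(\xi,o)\big)=\CO\big((r+|x_2|)|x|^3|\xi,o|\big),
\]
and $|x|^3|\xi,o|\leq|x|(|x|^4+S)$. By $(b)$ and $(c)$, for small $r$,
\[
\CD(\CB+yb)=2\CB_1(\xi)-r\big(\partial_e\CB(0)+y\partial_eb(0)\big)+\CO(\varrho S)\geq c(|\xi|^2+rS)-C\varrho S .
\]
Therefore, for small $\varrho$,
\begin{gather}
\{p,G_r\}\geq c\big(|\xi|^2+rS+r|x|^4\big)+5x_2W-C\varrho\big(S+(r+|x_2|)|x|^4\big),\label{eA}\\
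p-1\geq-x_2W+cS-C\varrho|x_2||x|^4.\label{eB}
\end{gather}
If $\varrho\leq2\epsilon_0r$ and $\epsilon_0$ is small, \eqref{eA} gives \eqref{esc} with $\beta_r=0$.

Let now $\beta=5-x_2(x_2^2+r^2)^{-1/2}$. Then $(5-\beta)x_2W+r|x|^4\geq c(r+|x_2|)|x|^4$. So, if $\rho_1$ is small,
\[
\{p,G_r\}+\beta(p-1-\CE)\geq c\big(S+(r+|x_2|)|x|^4\big)-6\max(\CE,0).
\]
For $\varrho\geq\epsilon_0r$, we have $S+r|x|^4\geq c\epsilon_0^4r^5$, and the last term is absorbed if $C_0$ is large. Thus \eqref{esc} holds with $\beta_r=\beta\,\vartheta(\varrho/\epsilon_0r)$, where $0\leq\vartheta\leq1$ vanishes on $[0,1]$ and equals $1$ on $[2,\infty[$. The last assertion follows by letting $r\to0$ in the previous inequality.
\end{proof}

For $0<\rho_0\ll\rho_1$, let $Z$ be the set of $\rho=(x',\xi')$ with $|x'|\leq4\rho_0$ such that $(\rho,y,\eta)$, with $\sigma=1$, belongs to $\Gamma$ for some $y\leq4\rho_0$ and some $\eta$.

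\begin{lemma}\sl\label{l4}
If $\rho_0$ is small enough, then $Z$ is compact, $|\rho|\leq C|x'|$ on $Z$, and $x\cdot\xi>0$ on $Z\setminus\{0\}$.
\end{lemma}

\begin{proof}
On $p=1$, the sum of squares in \eqref{p0} equals $-Y\leq|V|$. This gives the first two claims.

Consider a point of $\Gamma$ as in the definition of $Z$. By Lemma \ref{l1} $ii)$, its past converges to $\gamma_+$ and lies in $1\leq X_4\leq1+4\rho_0$. If $\rho_0$ is small, this past stays in $|(\rho,y)|<\rho_1$. Otherwise, letting $\rho_0\to0$, we would find a point with $|(\rho,y)|=\rho_1$ whose past is bounded and contained in $X_4=1$, contrary to Lemma \ref{l1} $i)$.

Since $G_0=x\cdot\xi$ does not depend on $\eta$, it is continuous along the ray, and its derivative is $\frac12\{p,G_0\}$ almost everywhere, also on gliding segments. By Lemma \ref{l3}, $G_0$ is non-decreasing, and it tends to $0$ as $t\to-\infty$. If $G_0\leq0$ at our point, then $x_2=0$ on the whole past. The ray is then closed by Lemma \ref{l1} $i)$, and $\rho=0$.
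\end{proof}

For $a=a_2\eta^2+2a_1\eta+a_0$, with coefficients depending on $(\rho,y)$, we set
\[
\op(a)=hD_y\,a_2^w\,hD_y+hD_y\,a_1^w+a_1^w\,hD_y+a_0^w,
\]
where $a_j^w$ is the semiclassical Weyl quantization in $x'$. Let $j(x',y)$ be the density of the Lebesgue measure and $h=1/m$. Acting on $e^{im\theta}j^{-1/2}\mathbf u(x',y)$, the operator $-h^2\Delta$ becomes $P=\op(p+h^2p_2)$, where $p_2(x',y)$ is analytic.

\section{Localization of the resonant states}\label{s3}

From now on, cut-off functions are of Gevrey class $5/4$. We denote by $\WF^3$ the Gevrey $3$ wave front set. We use the following theorem of Lebeau \cite{Le}, on which \cite{BLR} is based.

\begin{theorem}[Lebeau]\sl\label{tL}
Assume that $\partial\Omega$ is analytic, and let $U\in C^\infty(\R\times\overline\Omega)$ solve the Dirichlet wave equation. Its Gevrey $3$ boundary wave front set $\SSb^3(U)$ is a closed subset of the compressed characteristic set, and is a union of maximal generalized bicharacteristics in the sense of \cite{MS}.
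\end{theorem}

We only need three properties of $\SSb^3(U)$. Over $\Omega$, it equals $\WF^3(U)$. Over the boundary, it contains $\WF^3(\partial_\nu U|_{\R\times\partial\Omega})$. It is empty over any open subset of $\R\times\overline\Omega$ on which $U$ is Gevrey $3$ up to the boundary.

Suppose that Theorem \ref{t1} fails for some $\delta$. Then there are resonances $\lambda_j$ such that $k_j=\re\lambda_j$ satisfies $k_{j+1}\geq2k_j>0$ and $|\im\lambda_j|\leq k_j^\delta$. The outgoing solutions of the Dirichlet problem at $\lambda_j$ form a non-zero space of finite dimension, on which the circle acts. So we can choose such a solution $u_j$ with angular dependence $e^{im_j\theta}$. By the conjugation symmetry, we may assume $m_j\geq0$. Passing to a subsequence, we may also assume that the direction of $(k_j,m_j)$ converges.

Let $K\subset B(R)$, and normalize $u_j$ in $L^2(\Omega\cap B(R+2))$. For $|X|>R+1$,
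\begin{equation}\label{out}
u_j(X)=\int e^{i\lambda_j|X-\widetilde X|}a(\lambda_j,|X-\widetilde X|)f_j(\widetilde X)\,d\widetilde X ,
\end{equation}
where $f_j=\CO_{L^2}(k_j)$ is supported in $B(R+1)$. The amplitude $a$ of the free resolvent is holomorphic, and polynomially bounded in $\lambda_j$. By elliptic regularity, each derivative of $u_j$ is $\CO(e^{Ck_j^\delta})$ on bounded subsets of $\overline\Omega$. Hence
\[
U(t,X)=\sum_je^{-k_j^{1/4}}e^{-i\lambda_jt}u_j(X)
\]
is a smooth solution of the Dirichlet wave equation. A tilde over $U$ or $u_j$ denotes the extension by zero. When $\tau<0$, we associate to $(t,X,\tau,\Xi)$ the point $(X,\Xi/|\tau|)$.

\begin{lemma}\sl\label{l5}
In $\{\tau<0\}$, the set $\SSb^3(U)$ is contained in $\Gamma$, and $\WF^3(\widetilde U)$ projects into $\SSb^3(U)$.
\end{lemma}

\begin{proof}
Let $|X|>R+1$. By \eqref{out}, $U$ extends near $(t,X)$ as a bounded holomorphic function to the set where $\im(t-|X-\widetilde X|)<0$ for all $\widetilde X\in B(R+1)$. By \cite[Theorem 8.4.8]{Ho}, its analytic wave front set there lies in the closed convex cone generated by the vectors $(-1,(X-\widetilde X)/|X-\widetilde X|)$. In particular, $X\cdot\Xi>0$ on it. A ray with unbounded past contains points with $|X|>R+1$ and $X\cdot\Xi<0$. So the first claim follows from Theorem \ref{tL}.

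The second claim only needs a proof over the boundary. Take such a point, with $\tau<0$, whose projection is not in $\SSb^3(U)$. Since $\Box\widetilde U$ is the single layer with density $\pm\partial_\nu U$, the point is not in $\WF^3(\Box\widetilde U)$. If it is not characteristic, it is not in $\WF^3(\widetilde U)$. If it is characteristic, consider a short segment of the free bicharacteristic through it, which meets $\partial K$ only once. Either the segment enters $K$, where $\widetilde U=0$, or it is a generalized bicharacteristic, and then it avoids $\SSb^3(U)$. In both cases it contains points outside $\WF^3(\widetilde U)$. We conclude by the propagation of Gevrey singularities for operators with constant coefficients \cite[Section 8.6]{Ho}.
\end{proof}

To return to the $u_j$, let $\chi_0\geq0$ be a non-zero cut-off in time. Since the $k_j$ are lacunary, we have in $L^2_{\rm loc}$
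\[
\int\chi_0(t)e^{ik_jt}\widetilde U\,dt=a_j\widetilde u_j+\CO(e^{-ck_j^{4/5}}),\qquad a_j\geq e^{-2k_j^{1/4}}
\]
for large $j$. Consequently, in any analytic coordinates,
\begin{equation}\label{tr}
\widehat{\chi\widetilde u_j}(k_j\Xi)=\CO(e^{-ck_j^{1/3}})\quad\text{for }\Xi\in\Sigma,
\end{equation}
whenever $\Sigma$ is compact and $\WF^3(\widetilde U)$ contains no point $(0,X,-1,\Xi)$ with $X\in\supp\chi$ and $\Xi\in\Sigma$.

\begin{lemma}\sl\label{l6}
The set $\WF^3(\widetilde U)$ meets $\{\tau<0\}$, and $m_j/k_j\to1$.
\end{lemma}

\begin{proof}
Suppose that the first claim fails, and let $\chi=1$ on $B(R+2)$. By \eqref{tr}, $\one_{|D|\leq2k_j}\chi\widetilde u_j\to0$ in $L^2$. Over $\Omega$, the set $\WF^3(U)$ is characteristic, so it does not meet $\{\tau\leq0\}$. Therefore $u_j\to0$ in $L^2(\supp\nabla\chi)$. Since $\|\nabla(\chi u_j)\|^2=\re(\lambda_j^2)\|\chi u_j\|^2+\|u_j\nabla\chi\|^2$, we get
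\[
\|\chi u_j\|\leq o(1)+(2k_j)^{-1}\|\nabla(\chi u_j)\|\leq o(1)+\tfrac12\|\chi u_j\|,
\]
which contradicts the normalization.

Take now a point of $\WF^3(\widetilde U)$ with $\tau=-1$. By Lemma \ref{l5}, $\sigma=\pm1$ there. So we can choose local coordinates in which the circle acts by translation of a variable $\theta$. The $j$-th term of $\widetilde U$ depends on $(t,\theta)$ through $e^{-i\lambda_jt+im_j\theta}$. After a cut-off, the Fourier transform of $\widetilde U$ is thus $\CO(e^{-c|\tau,\sigma|^{4/5}})$ when $(\tau,\sigma)$ stays away from the limit direction of $(-k_j,m_j)$. Hence this direction is $(-1,\sigma)$, and $\sigma=1$ since $m_j\geq0$.
\end{proof}

We drop the index $j$, set $h=1/m_j$ and $E=h^2\lambda_j^2$, and write $u_j=e^{im_j\theta}j^{-1/2}\mathbf u$ near $\gamma_+$. Thus
\begin{equation}\label{E}
(P-E)\mathbf u=0,\qquad\CE:=\re E-1\to0,\qquad\im E=\CO(h^{1-\delta}).
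\end{equation}
Let $T$ be the FBI transform in $x'$ (see Appendix \ref{sA}). A quantity is \emph{negligible} if it is $\CO(e^{-ch^{-1/3}})$ for some $c>0$; for functions, this refers to the $L^2$ norm. A family of smooth functions $u(x',y)$, $0\leq y\leq\rho_1$, is \emph{tame} if each of its Schwartz seminorms is at most $e^{o(h^{-1/3})}$. It is \emph{concentrated} on a closed set $Z'\subset T^*\R^d$ if, for all $\delta_1>0$, $Tu$ is negligible on $\{\dist(\rho,Z')\geq\delta_1\}$.

\begin{proposition}\sl\label{p1}
There is a cut-off $u_0$ of $\mathbf u$, equal to $\mathbf u$ near the origin and supported in $y\leq2\rho_0$, which is tame and concentrated on $Z$, and such that $(P-E)u_0$ is concentrated on a compact set $Z_1\subset Z\setminus\{0\}$.
\end{proposition}

\begin{proof}
Let $u_1=\chi_1(x')\chi_2(y)\mathbf u$. Here $\chi_1=1$ on $|x'|\leq3\rho_0$ and $\chi_2=1$ on $y\leq\rho_0$, and they are supported in $|x'|<4\rho_0$ and $y<2\rho_0$ respectively. Near $\supp\chi_1\chi_2'$, we have $Y\geq c>0$. By \eqref{p0} and Agmon's estimate, $\mathbf u$ and its derivatives are $\CO(e^{-c/h})$ there. Hence $(P-E)u_1$ is concentrated on $Z'=Z\cup\{|x'|\geq3\rho_0\}$.

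Let $\mathsf d=\min(1,\dist(\rho,Z'))$ and $\phi=\epsilon h^{-1/3}\mathsf d$, with $0<\epsilon\leq1$. In $\re\<e^{2\phi}T(P-E)u_1,Tu_1\>$, we integrate by parts in $y$. By Lemma \ref{lA} $i)$, we can replace the coefficients and the tangential derivatives by their symbols, with relative errors $\CO(h^{1/2})$. The ellipticity of $P$ gives
\[
\|e^\phi\xi'Tu_1\|+\|hD_ye^\phi Tu_1\|\leq C\|e^\phi Tu_1\|+C\|e^\phi T(P-E)u_1\| ,
\]
with $C$ independent of $\epsilon$. We extend $u_1$ by zero for $y<0$, which keeps it in $H^1$. For a large fixed $M$, it follows that
\[
\|e^\phi Tu_1\|\leq C\big\|e^\phi\one_{|\xi'|\leq M}\one_{|hD_y|\leq M}Tu_1\big\|+C\|e^\phi T(P-E)u_1\| .
\]
Fix $\delta_1>0$. Without the weight, both functions on the right are negligible on $\{\mathsf d\geq\delta_1\}$. For the first one, this follows from Lemma \ref{l5}, \eqref{tr} and $m_j/k_j\to1$. So, for small $\epsilon$, the right-hand side is $\CO(e^{2\epsilon\delta_1h^{-1/3}})$, and $Tu_1$ is negligible on $\{\mathsf d\geq3\delta_1\}$. Thus $u_1$ is concentrated on $Z'$.

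Set $u_0=\chi_3(x')u_1$, where $\chi_3=1$ on $|x'|\leq\rho_0$ and is supported in $|x'|<2\rho_0$. Lemma \ref{lA} $ii)$ gives the result with $Z_1=Z\cap\{|x'|\geq\rho_0\}$.
\end{proof}

\section{Proof of Theorem \ref{t1}}\label{s4}

We keep the assumptions of Section \ref{s3}. By Lemma \ref{l4}, we can fix $\rho_0$ and $c_0>0$ such that $|\rho|<\rho_1/4$ and $|x\cdot\xi|<1/2$ on $Z$, and $x\cdot\xi>2c_0$ on $Z_1$. Set
\[
r_0=h^{2/15},\qquad r=\max\big(r_0,(C_0\max(\CE,0))^{1/5}\big),\qquad A=G_r^w .
\]
Then $r\to0$, \eqref{esc} applies, and $A$ is self-adjoint and acts on $x'$ only. The heart of the proof is the following estimate.

\begin{proposition}\sl\label{p2}
The function $\one_{]-\infty,c_0]}(A)u_0$ is negligible.
\end{proposition}

\begin{proof}
We write $\varepsilon_h$ for negligible quantities. Let $\|u\|_1^2=\|u\|^2+\|hD_yu\|^2$ on functions vanishing at $y=0$ and $y=\rho_1$, and let $\|\cdot\|_{-1}$ be the dual norm.

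\smallskip
\emph{Step 1: the weight.} Let $L=r_0^4$ and $t_0=r_0/\ln^2h$, so that $h/L=r_0^{7/2}\ll t_0$. For a small $\epsilon>0$ and $g\in\R$, define
\[
\omega(g)=\big(t_0\<g/L\>^{-1}+\epsilon h^{2/3}\big)\<g\>^{-2},\qquad F(g)=\exp\Big(-\frac1h\int_{c_0}^g\omega\Big),\qquad\widetilde F=\omega^{1/2}F,
\]
and put $v=F(A)u_0$ and $w=\widetilde F(A)u_0=\omega(A)^{1/2}v$. The first term of $\omega$ contributes $\CO(t_0L|\ln h|/h)=o(h^{-1/3})$ to the exponent. Hence
\[
F\leq e^{4\epsilon h^{-1/3}},\qquad F\geq1\ \text{ on }g\leq c_0,\qquad F\leq e^{-c\epsilon h^{-1/3}}\ \text{ on }g\geq2c_0 .
\]
It is enough to prove that $v$ is negligible.

In the strip $|\im g|\leq L/2$, the function $\omega$ is holomorphic, has positive real part, and $|\omega(g)|\asymp\omega(\re g)\leq2t_0$. Write $f(g)=\int e^{isg/h}\widehat f(s)\,ds$. Shifting the contour, we get
\begin{equation}\label{hat}
|s\widehat f(s)|\leq e^{5\epsilon h^{-1/3}}e^{-L|s|/2h}\qquad\text{for }f=F\text{ and }f=\widetilde F .
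\end{equation}
We fix $\epsilon$ so small that the finitely many negligible quantities provided below by Proposition \ref{p1} and Lemma \ref{lA} remain negligible after multiplication by $e^{20\epsilon h^{-1/3}}$. By Lemma \ref{lA} $iii)$, the functions $F(A)(P-E)u_0$ and $\widetilde F(A)(P-E)u_0$ are negligible, and $\|\one_{|A|\geq1}v\|_1=\varepsilon_h$. In particular,
\begin{equation}\label{vw}
\|v\|_1^2\leq Ch^{-1}\|w\|_1^2+\varepsilon_h .
\end{equation}
Moreover, $w=\int\widehat{\widetilde F}(s)e^{isA/h}u_0\,ds$ and $L/h\gg h^{-1/3}$. By \eqref{hat} and Lemma \ref{lA} $iii)$,
\begin{equation}\label{loc}
\<\rho\>^2Tw\ \text{ and }\ ThD_yw\ \text{ are negligible on }|\rho|\geq\rho_1/2 .
\end{equation}

\smallskip
\emph{Step 2: commutators.} Let $\kappa(\rho)$ be a cut-off supported in $|\rho|\leq\rho_1$ and equal to $1$ near $|\rho|\leq\rho_1/2$. Set
\[
P_k=\op\big(\CD^k(\kappa(p-1+h^2p_2))\big).
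\]
These operators are symmetric, and $(P-1)u_0-P_0u_0$ is negligible by Lemma \ref{lA} $ii)$. By the Calder\'on--Vaillancourt theorem, $\|P_k\|_{1\to-1}\leq C^{k+1}k!^{5/4}$. Since $G_r$ is quadratic, $[A,P_k]=ihP_{k+1}$ exactly. Taylor's formula for $e^{isA/h}P_le^{-isA/h}$ gives
\begin{equation}\label{com}
\Big\|f(A)P_l-\sum_{k<J}\frac{i^k}{k!}P_{l+k}\,h^kf^{(k)}(A)\Big\|_{1\to-1}\leq\frac{\|P_{l+J}\|_{1\to-1}}{J!}\int|s|^J|\widehat f(s)|\,ds .
\end{equation}
We apply this with $l=0$, $f\in\{F,\widetilde F\}$ and $J=\lfloor h^{-1/3}/2\rfloor$. By \eqref{hat}, the right-hand side is at most $e^{5\epsilon h^{-1/3}}(CJ^{5/4}h/L)^J$. This is negligible, because $J^{5/4}h/L\leq h^{1/20}$. For $1\leq k<J$, Cauchy's inequality on discs of radius $hk/r_0\leq L/2$ gives $|h^kf^{(k)}/f|\leq(Cr_0)^k$. So the $k$-th term, applied to $u_0$, is bounded by $(Ck^{1/4}r_0)^k\|f(A)u_0\|_1\leq(Ch^{1/20})^k\|f(A)u_0\|_1$. Therefore, for $u=f(A)u_0$,
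\begin{equation}\label{exp}
\Big\|(P_0+1-E)u+\sum_{k=1}^{59}\frac{i^k}{k!}P_k\frac{h^kf^{(k)}}f(A)u\Big\|_{-1}\leq Ch^3\|u\|_1+\varepsilon_h .
\end{equation}

\smallskip
\emph{Step 3: a norm for the errors.} Put $\mathsf n^2=\min(1,|\xi|^2+|o|^2+|x|^4)$ and
\[
\CN_0(u)^2=\int(\mathsf n^2+y)|Tu|^2+\|hD_yu\|^2,\qquad\CN(u)^2=\CN_0(u)^2+r^5\|u\|^2 .
\]
Note that $hr^{-1}\|u\|_1^2\leq hr^{-6}\CN(u)^2\leq t_0\CN(u)^2$.

By \eqref{nf}, the coefficients of $\eta^2$, $\eta$ and $1$ in the symbol of $P_k$ are respectively $\CO(1)$, $\CO(\mathsf n)$ and $\CO(\mathsf n^2+y+r^5)$. Indeed, $\CD^k(x_2W)=\CO((r+|x|)^5)$ and $\CD^k(x_2\ell\cdot(\xi,o))=\CO((r+|x|)^4|\xi,o|)$. By Lemma \ref{lA} $iv)$,
\begin{equation}\label{N1}
|\<P_ku,u'\>|\leq C_k\,\CN(u)\CN(u').
\end{equation}

We say that a function $f$ has size $M$ if $|f^{(l)}(g)|\leq C_lM(L+|g|)^{-l}$ for all $l\geq0$. Then $\int|s|^J|\widehat f|\leq C_JM(h/L)^J$ for $J\geq1$. For such an $f$, and for $\widehat\beta=T^*\beta_rT$, we claim that
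\begin{equation}\label{N2}
\CN(f(A)u)\leq CM\,\CN(u),\qquad\qquad\CN(\widehat\beta u)\leq C\,\CN(u).
\end{equation}
To see this, choose finitely many smooth real functions $b_l(\rho)$, constant outside a compact set, with $\sum b_l^2\asymp\mathsf n^2$. We have $\|b_lTu\|^2=\|b_l^wu\|^2+\CO(h)\|u\|^2$. Next, $[b_l^w,f(A)]=\CO(Mh/L)$ as in \eqref{com}, and $f(A)$ commutes with $y$ and $D_y$. By Lemma \ref{lA} $iv)$, the commutators of $\widehat\beta$ with $b_l^w$ and $hD_y$ are $\CO(h/r)$. Since $h$, $(h/L)^2$ and $(h/r)^2$ are at most $r^5$, \eqref{N2} follows.

\smallskip
\emph{Step 4: two identities.} For $1\leq k\leq59$, the functions $h^k\widetilde F^{(k)}/\widetilde F$ have size $t_0$. Thus \eqref{exp}--\eqref{N2} give
\begin{equation}\label{I1}
|\<(P_0+1-E)w,u'\>|\leq\big(Ct_0\CN(w)+\varepsilon_h\big)\CN(u').
\end{equation}
On the other hand, $h^kF^{(k)}/F=\omega f_k$, where $f_1=-1$ and $f_k$ has size $t_0$ for $k\geq2$. We have
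\[
\<P_k(\omega f_k)(A)v,v\>=\<f_k(A)w,\omega(A)^{1/2}P_kv\>.
\]
Apply \eqref{com} with $f=\omega^{1/2}$ and $J=7$. The function $h^l(\omega^{1/2})^{(l)}/\omega^{1/2}$ has size $(h/L)^l$, and $(h/L)^7\leq h^3$. By \eqref{vw}, \eqref{N1} and \eqref{N2}, the last expression is therefore $\CO(t_0)\CN(w)^2+\varepsilon_h$ for $k\geq2$, and it equals $-\<P_1w,w\>+\CO(t_0)\CN(w)^2+\varepsilon_h$ for $k=1$. We now pair \eqref{exp}, for $f=F$, with $v$ and take the imaginary part. This gives
\begin{equation}\label{I2}
\<P_1w,w\>\leq|\im E|\,\|v\|^2+Ct_0\CN(w)^2+\varepsilon_h .
\end{equation}

\smallskip
\emph{Step 5: positivity.} For $a=a_2\eta^2+2a_1\eta+a_0$, put
\[
a[w]=a_2|ThD_yw|^2+2a_1\re\big(ThD_yw\,\overline{Tw}\big)+a_0|Tw|^2 .
\]
This is non-negative wherever $a\geq0$ for all real $\eta$. By Lemma \ref{lA} $iv)$ and \eqref{loc},
\[
\<P_1w,w\>+\re\<(P_0+1-E)w,\widehat\beta w\>=\int_{|\rho|\leq\rho_1/2}\big(\{p,G_r\}+\beta_r(p-1-\CE)\big)[w]+\CO\Big(\frac hr\Big)\|w\|_1^2+\varepsilon_h .
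\]
Combining this with \eqref{esc}, \eqref{I1} and \eqref{I2}, we obtain
\begin{equation}\label{pos}
\|\xi Tw\|^2+r\CN_0(w)^2\leq C|\im E|\,\|v\|^2+Ct_0\CN(w)^2+\varepsilon_h .
\end{equation}

We claim that $\CN(w)\leq C\CN_0(w)+\varepsilon_h$. If $r=r_0$, this follows from the lower bound for the Airy operator,
\[
\|hD_yw\|^2+\<yw,w\>\geq h^{2/3}\|w\|^2=r^5\|w\|^2 .
\]
Otherwise $r^5=C_0\CE$. Then \eqref{I1} with $u'=w$ gives
\[
\CE\|w\|^2\leq\<P_0w,w\>+Ct_0\CN(w)^2+\varepsilon_h\leq C\CN_0(w)^2+Ct_0\CN(w)^2+\varepsilon_h,
\]
and the claim follows again. Since $t_0=o(r)$, \eqref{pos} becomes
\begin{equation}\label{Q}
\CQ:=\|\xi Tw\|^2+r\CN(w)^2\leq C|\im E|\,\|v\|^2+\varepsilon_h .
\end{equation}

\smallskip
\emph{Step 6: absorption.} Let $w'=(A/L)\<A/L\>^{-1}w$. By \eqref{N2}, $\CN(w')^2\leq C\CQ/r$. We have $|G_r|\leq C(r+|x|)|\xi|$ and $(r+|x|)^2\leq Cr^{-3}(r^5+|x|^4)$, and also $\|w\|^2\leq r^{-6}\CQ$. So Lemma \ref{lA} $iv)$ and \eqref{loc} yield
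\[
|\<Aw,w'\>|\leq Cr^{-3/2}\|\xi Tw\|\,\CN(w')+Ch\|w\|^2+\varepsilon_h\leq Cr^{-2}\CQ+\varepsilon_h .
\]
Hence
\[
\big\<\<A/L\>w,w\big\>\leq\|w\|^2+L^{-1}|\<Aw,w'\>|\leq Cr_0^{-6}\CQ+\varepsilon_h .
\]
For $|g|\leq1$, we have $1\leq2t_0^{-1}\<g/L\>\omega(g)$. Using \eqref{Q} and \eqref{E}, we conclude that
\[
\|v\|^2\leq Ct_0^{-1}r_0^{-6}\CQ+\varepsilon_h\leq Ch^{1/15-\delta}(\ln h)^2\|v\|^2+\varepsilon_h .
\]
Since $\delta<1/15$, the function $v$ is negligible.
\end{proof}

We can now prove Theorem \ref{t1}. By Lemma \ref{l4}, there is a real cut-off $\chi_4(x')$, equal to $1$ near $0$, such that $|x\cdot\xi|<c_0/2$ on $Z\cap\supp\chi_4$. By Lemma \ref{lA} $ii)$ and $iii)$, $\one_{A>c_0}\chi_4^2u_0$ is negligible. With Proposition \ref{p2}, this shows that
\[
\|\chi_4u_0\|^2=\<\one_{A\leq c_0}u_0,\chi_4^2u_0\>+\<u_0,\one_{A>c_0}\chi_4^2u_0\>
\]
is negligible. The same argument applies near $\gamma_-$. Thus $\|u_j\|_{L^2(\Omega\cap\mathcal V)}=\CO(e^{-ck_j^{1/3}})$ for a neighborhood $\mathcal V$ of $\gamma_+\cup\gamma_-$.

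The function $e^{\lambda_js}u_j(X)$ is harmonic in $(s,X)$ and vanishes on an analytic boundary. We apply the estimates of Morrey and Nirenberg \cite{MN} to it, on balls of radius $c\min(1,|\alpha|/k_j)$. On a smaller neighborhood, they give
\[
|\partial^\alpha u_j|\leq C^{|\alpha|+1}(|\alpha|+k_j)^{|\alpha|+n}e^{-ck_j^{1/3}} .
\]
Summing over $j$, we see that $U$ is Gevrey $3$ up to the boundary near $\R\times\gamma_\pm$. By Lemma \ref{l1} $ii)$, every ray in $\Gamma$ enters this neighborhood. Theorem \ref{tL} and Lemma \ref{l5} then show that neither $\SSb^3(U)$ nor $\WF^3(\widetilde U)$ meets $\{\tau<0\}$. This contradicts Lemma \ref{l6}, and Theorem \ref{t1} is proved.

\section{Proof of Theorem \ref{t2}}\label{s5}

We first construct quasimodes. Let $h=1/m$, with $m$ a large integer. In a metaplectic representation where $x$ and half of the variables $o$ are positions, let $\varphi$ be the product of $\exp(-h^{-8/9}|x|^2)$ and of the ground state of $\CB_2^w$, whose eigenvalue is $\kappa_0h$. Let $-\kappa_1$ be the first zero of the Airy function, and set
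\[
\mathbf u=\varphi\,\operatorname{Ai}\big((10h^2)^{-1/3}y-\kappa_1\big),\qquad E=1+\kappa_1(10h^2)^{1/3}+\kappa_0h .
\]
Then $\mathbf u$ vanishes at $y=0$, and $\op(1+\CB_2+10\eta^2+y)\mathbf u=E\mathbf u$. In any product applied to $\mathbf u$, the quantizations of $x,\xi,o,\eta,y$ contribute the factors $h^{4/9},h^{5/9},h^{1/2},h^{1/3},h^{2/3}$ respectively. By \eqref{nf}, all the other monomials in the Taylor expansion of $p$ contribute $\CO(h^{10/9})$. A fixed cut-off near the origin only adds $\CO(h^\infty)$. We thus obtain functions $u_m$ in the domain of $\Delta_D$, supported near $\gamma_+$, and real numbers $\mu_m=m\sqrt E\sim m$, such that
\begin{equation}\label{qm}
\|u_m\|=1,\qquad\|(-\Delta_D-\mu_m^2)u_m\|\leq Cm^{8/9}.
\end{equation}
In particular, $\|R_\chi(\mu_m)\|\geq c'\mu_m^{-8/9}$ for some $c'>0$.

We now use a maximum principle in the manner of \cite[Lemma 4.7]{Bu04}. Suppose that the upper limit in Theorem \ref{t2} is smaller than $Ma$, for some $M>0$. Consider
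\[
H(\lambda)=\lambda^{8/9}\exp\big(-\tfrac9{10}iM\lambda^{10/9}\big)R_\chi(\lambda)
\]
for $\re\lambda\geq k_0$ and $-a\leq\im\lambda\leq M^{-1}(\re\lambda)^{-1/9}$. By Theorem \ref{t1}, $H$ is holomorphic there if $k_0$ is large. By Theorem \ref{t1} and \cite[Lemma 1]{TZ}, its norm is at most $\exp(C|\lambda|^C)$. The exponential factor has modulus $\exp(M(\re\lambda)^{1/9}\im\lambda+o(1))$. So $H\to0$ on the lower boundary. On the upper boundary, $\|R(\lambda)\|\leq|\im\lambda^2|^{-1}$ gives $\|H\|\leq2M+o(1)$.

By the Phragm\'en--Lindel\"of principle, $H$ is bounded. Applying the same principle to $\lambda(\lambda+k_1)^{-1}H$ with $k_1$ large, we get $\limsup\|H\|\leq2M$ as $\re\lambda\to+\infty$. Taking $\lambda=\mu_m$ yields $M\geq c'/2$, which proves the first assertion.

By \cite[Theorem 6.1]{BP13}, we have $\|R_\chi(\lambda)\|\leq C\|\one_{\CC_{b,b'}}R(\lambda)\one_{\CC_{b,b'}}\|$ on the line $\im\lambda=-a$, for $\re\lambda$ large. This gives the second assertion.

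\section{Proof of Corollary \ref{c1}}\label{s6}

In odd dimension, the resonances form a discrete subset of $\im\lambda<0$ which is symmetric under $\lambda\mapsto-\overline\lambda$. So $i)$ follows from Theorem \ref{t1}.

For $t\neq0$, the wave trace equals $\sum e^{-i\lambda|t|}$, where the sum runs over the resonances counted with multiplicity, and there are $\CO(R^n)$ of them in $|\lambda|\leq R$ (see \cite{Me82,Me84,SZ94}). By Theorem \ref{t1}, all but finitely many satisfy $\im\lambda\leq-c|\lambda|^\delta$. The series and all its derivatives therefore converge locally uniformly for $t\neq0$, which proves $ii)$.

Let $e^{-it\CG}$ be the wave group on the energy space, and let $f_m$ be the datum $(u_m,-i\mu_mu_m)$, normalized in energy. By \eqref{qm} and Duhamel's formula,
\[
\|e^{-it\CG}f_m-e^{-it\mu_m}f_m\|\leq C|t|m^{-1/9}.
\]
Take $\phi\in C_0^\infty(\R)$ with integral $1$, and set $g_m=\int\phi(t)e^{it\mu_m}e^{-it\CG}f_m\,dt$. These data are supported in a fixed ball, and they satisfy $\|\CG^kg_m\|\leq C_km^k$ and $\|g_m-f_m\|\leq Cm^{-1/9}$. At the time $t_m=cm^{1/9}$, with $c$ small, the local energy of $e^{-it\CG}g_m$ is thus at least $1/4$.

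Consider the Fr\'echet space of data in $\bigcap_kD(\CG^k)$ supported in that ball. If each of them had local energy $\CO(\varepsilon(t))$, the Banach--Steinhaus theorem would give $1\leq C\varepsilon(t_m)m^{2k}$ for some $k$. This contradicts $\varepsilon(t)=\CO(t^{-\infty})$ and proves $iii)$.

\appendix

\section{Properties of the FBI transform}\label{sA}

Let $\varphi_\rho$ be the normalized Gaussian coherent state centered at $\rho\in T^*\R^d$. The FBI transform $Tu(\rho,y)=(2\pi h)^{-d/2}\<u(\cdot,y),\varphi_\rho\>$ is an isometry on $L^2$. All symbols below may depend on $y$ and $h$, with uniform bounds.

\begin{lemma}\sl\label{lA}
$i)$ Let $a$ be linear, or satisfy $|\partial^\alpha a|\leq C^{|\alpha|+1}\alpha!^{5/4}$. If $|\phi(\rho)-\phi(\rho')|\leq h^{-1/3}\min(1,|\rho-\rho'|)$, then
\[
\|e^\phi(Ta^w-aT)u\|\leq Ch^{1/2}\|e^\phi Tu\| .
\]

$ii)$ Let $u$ be tame and concentrated on $Z'$. Then so are its derivatives. If $|\partial^\alpha a|\leq C^{|\alpha|+1}\alpha!^{5/4}\<\rho\>^2$, then $a^wu$ is concentrated both on $Z'$ and on $\supp a$.

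$iii)$ Let $u$ be tame and concentrated on a compact set $Z'\subset\{|\rho|<\rho_1/4\}$, and let $r\to0$. If $I\subset\R$ is closed and disjoint from $G_0(Z')$, then $\one_I(G_r^w)u$ is negligible. Moreover, $\<\rho\>^2Te^{isG_r^w/h}u$ is negligible on $|\rho|\geq\rho_1/2$, uniformly for small $s$, and its norm is at most $e^{C|s|+o(h^{-1/3})}$ for all $s$.

$iv)$ If $a\in C_b^\infty$ and $\beta$ is bounded and Lipschitz, then
\[
\<\beta Ta^wu,Tu'\>=\<\beta aTu,Tu'\>+\CO\big(h\|\beta\|_{W^{1,\infty}}\big)\|u\|\|u'\| .
\]
For $\beta=1$, this also holds when $a$ is a polynomial of degree $2$.
\end{lemma}

\begin{proof}
Up to a factor of modulus $1$, the kernel of $Ta^wT^*$ is
\[
(2\pi^2h)^{-d}\int a\Big(\frac{\rho+\rho'}2+\sqrt h\,\zeta\Big)e^{-|\zeta|^2}e^{i\mathcal J(\rho-\rho')\cdot\zeta/\sqrt h}\,d\zeta ,
\]
where $\mathcal J$ is the symplectic matrix. This is the Fourier transform of a Gevrey function. Under the assumptions of $i)$, the kernel of $Ta^wT^*-aTT^*$ is therefore
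\[
\CO(h^{1/2-d})\exp\big(-c(|\rho-\rho'|/\sqrt h)^{4/5}\big).
\]
Since $|\phi(\rho)-\phi(\rho')|\leq h^{1/15}(|\rho-\rho'|/\sqrt h)^{4/5}$, Schur's test gives $i)$.

For a tame family, interpolation shows that negligibility is preserved by polynomial weights in $\rho$ and by derivatives in $y$. Under the assumptions of $ii)$, the above formula bounds the kernel of $Ta^wT^*$ by
\[
Ch^{-d}\<\rho\>^2\exp\Big(-c\Big(\frac{|\rho-\rho'|}{\sqrt h}\Big)^{4/5}-\frac ch\dist\Big(\frac{\rho+\rho'}2,\supp a\Big)^2\Big),
\]
and $ii)$ follows since $h^{-2/5}\gg h^{-1/3}$.

In $iii)$, up to a negligible error, $u$ is a superposition of the $\varphi_\rho$ with $\rho$ close to $Z'$. Expressing $G_r^w$ by creation and annihilation operators centered at $\rho$, we get
\[
\|(G_r^w-G_r(\rho))^k\varphi_\rho\|\leq(C\sqrt{hk})^k\qquad\text{for }k\leq1/h .
\]
With $k=\lfloor c/h\rfloor$ and $c$ small, this gives $\one_I(G_r^w)\varphi_\rho=\CO(e^{-c'/h})$. The other assertions hold because $e^{isG_r^w/h}$ is the metaplectic operator of the dilation of $x+re$ by $e^s$. It maps $\varphi_\rho$ to a Gaussian centered at distance $\CO(s)$ from $\rho$, for small $s$.

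Finally, $iv)$ is the composition formula of the Wick calculus, together with the fact that $a^w-T^*aT=\CO(h)$ when the derivatives of $a$ of order at least $2$ are bounded (see \cite[Section 2.4]{Ler}).
\end{proof}

\end{document}
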